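# Countable Lebesgue spectrum for a dense set of minimal area-preserving flows with simple saddles in any genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider smooth area-preserving flows on a closed orientable surface of genus $g\geq2$ that have only simple saddles and no saddle connections. Almost every such flow is known to have singular spectrum. We prove that flows with countable Lebesgue spectrum are nevertheless $C^\infty$-dense in this class, in every genus $g\geq 2$, and that real-analytic examples exist. The flows are limits of periodic flows. Each approximation has a tower of almost full measure along which the shearing effects of the saddles fail to cancel. We show that this makes the spectral measures of the approximations converge in total variation.

A flow on a surface of higher genus must have fixed points, and for area-preserving flows the mildest possibility is that all of them are simple saddles. How chaotic such a flow can be is an old question. Katok, Sinai and Stepin [KSS] asked in 1975 whether it can be mixing, and expected that it cannot. The problem of the spectral type of smooth surface flows appears in the survey of Katok and Thouvenot [KT, §6.3.2].

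For *typical* flows both questions are settled. Ulcigrai [Ul] proved absence of mixing, and Frączek, Kanigowski and Ulcigrai [FKU] proved that the spectrum is singular. Much less is known about what can happen outside a set of full measure. Chaika and Wright [CW] constructed a mixing example in genus five, but did not determine its spectrum. The flows with Lebesgue spectrum of Fayad, Forni and Kanigowski [FFK] rely on a strongly degenerate fixed point. This leaves the question whether *a flow with only simple saddles can have Lebesgue spectrum*.

We show that it can, in every genus $g\geq2$, and that such flows are dense (Theorem 1). Section 1 contains the statements and their context, Section 2 the underlying result on special flows, and Section 3 an outline of the proof.

## 1. Main results and background

### 1.1. Background material

**1.1.1. Locally Hamiltonian flows.** Let $M$ be a closed, connected, oriented surface of genus $g\geq2$. Fix a smooth area form $\omega$ of total area one, with associated measure $\mu$. A smooth closed 1-form $\eta$ determines a vector field $X$ by $\imath_X\omega=\eta$, and hence an area-preserving flow $\varphi^\eta$. Every smooth flow preserving $\omega$ arises in this way.

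We only consider forms whose zeros are all simple (non-degenerate) saddles. The set $\Sigma$ of saddles then has $2g-2$ elements. At $p\in\Sigma$ the linear part of $X$ has eigenvalues $\pm\lambda_p$, and we call $\lambda_p>0$ the *exponent* of $p$. A *saddle connection* is a non-constant orbit that converges to saddles in both time directions. It is a *saddle loop* if the two saddles coincide.

Let $\mathcal M$ be the set of forms with only simple saddles and no saddle connections. Their flows are *minimal*: every half-orbit that does not converge to a saddle is dense [NZ, Theorem 3.1.7]. Almost every flow in the open set $\mathcal U_{\min}$ studied in [FKU] belongs to $\mathcal M$.

**1.1.2. Deformations.** The *periods* of a closed form are its integrals along paths with endpoints in $\Sigma$. They define a class in $H^1(M,\Sigma;\mathbb R)$. A *full space of deformations* is a finite-dimensional space $\mathcal V$ of smooth closed 1-forms such that

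- the 1-jet of every $\theta\in\mathcal V$ vanishes on $\Sigma$;
- the period map $\mathcal V\to H^1(M,\Sigma;\mathbb R)$ is onto.

Such spaces exist, since every class has a representative vanishing near $\Sigma$. For small $\theta\in\mathcal V$, the form $\eta+\theta$ has the same zeros and exponents as $\eta$. We always stay in such a neighbourhood of $\eta$.

**1.1.3. Spectral notions.** Write $\mathbf e(x)=e^{2\pi ix}$. The *spectral measure* $\sigma_{f,u}$ of two $L^2$ functions under a measure-preserving flow $\varphi$ is defined by
$$\langle f\circ\varphi_t,u\rangle=\int_{\mathbb R}\mathbf e(t\xi)\,d\sigma_{f,u}(\xi).$$
We set $\sigma_f=\sigma_{f,f}$ and indicate the flow by a superscript when necessary. Norms of measures are total variation norms. We will often use that
$$\|\sigma_{f,u}\|\le\|f\|\,\|u\|,\qquad \|\sigma_f-\sigma_u\|\le\|f-u\|\,(\|f\|+\|u\|).\tag{1.1}$$
The flow has *countable Lebesgue spectrum* if its action on the space $L^2_0$ of zero-mean functions is unitarily equivalent to countably infinitely many copies of the translation action on $L^2(\mathbb R)$.

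### 1.2. Lebesgue spectrum of flows with simple saddles

**1.2.1. Statements.** Our main result is the following.

**Theorem 1** (density of Lebesgue spectrum). *For every $g\geq2$, the flows with countable Lebesgue spectrum form a $C^\infty$-dense subset of $\mathcal M$.*

It is enough to vary finitely many parameters, keeping the exponents fixed.

**Theorem 2** (Lebesgue spectrum in families). *Let $\eta\in\mathcal M$. If $g=2$, assume that its two exponents are different. Then every full space of deformations $\mathcal V$ contains arbitrarily small forms $\theta$ such that $\eta+\theta\in\mathcal M$ and $\varphi^{\eta+\theta}$ has countable Lebesgue spectrum.*

Theorem 1 follows from Theorem 2. Indeed, if $g=2$ and the exponents coincide, pull $\eta$ back by a diffeomorphism close to the identity that fixes both saddles and has different Jacobians at them. The new form is in $\mathcal M$ and has distinct exponents.

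Taking $\mathcal V$ real-analytic gives the next statement (see Appendix B).

**Corollary 3** (analytic examples). *In every genus $g\geq2$ there is a real-analytic flow, preserving a real-analytic area form, that has only simple saddles, no saddle connections, and countable Lebesgue spectrum.*

Lebesgue spectrum implies mixing. So these flows are also mixing, including in genus two, a case raised in [CW].

**1.2.2. Previous results.** Singular spectrum was proved for special examples by Frączek and Lemańczyk [FL], for typical flows with two isomorphic saddles in genus two in [CFKU], and for typical flows in every genus in [FKU]. The last result shows that the flows of Theorem 1 have measure zero. Kanigowski, Okunev and Zelada [KOZ] recently proved that every ergodic flow in $\mathcal M$ is weakly mixing.

In the opposite direction, [FFK] proves countable Lebesgue spectrum for torus flows with a sufficiently degenerate stopping point. There the return time has a power singularity, while a simple saddle only creates a logarithmic one. In higher dimensions there are smooth examples without fixed points, such as the analytic toral flows of [AFK] and the recent diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum [OAI]. We know of no flow in $\mathcal M$ in the literature whose spectrum has been shown to have an absolutely continuous component.

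**1.2.3. Open questions.** Our method forces infinite multiplicity, and does not decide whether a flow in $\mathcal M$ can have Lebesgue spectrum of finite multiplicity. It gives no estimate of the dimension of the set of flows with Lebesgue spectrum. It also does not apply in genus two when the exponents are kept equal.

## 2. Special flows results

Given a map $T$ and a positive roof function $P$, the *special flow* moves points of $\{(h,s):0\le s<P(h)\}$ upwards at unit speed, with $(h,P(h))$ identified with $(Th,0)$. Our base maps are translations, and we use the invariant measure $dh\,ds$. We write $S_mP$ for the Birkhoff sums, defined for all $m\in\mathbb Z$ by $S_1P=P$ and $S_{m+l}P=S_mP+S_lP\circ T^m$.

### 2.1. Twist flows

Let $J$ be a compact interval, and let $Q$ be a positive $C^1$ function on $J$ whose derivative does not vanish. The special flow over the identity of $J$ under $Q$ is called a *twist flow*. Its *amplitude* is the length of $Q(J)$. Let $E$ be the operator that averages a function over each closed orbit, let $\Delta_0$ be the unit mass at $0$, and put
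$$\Omega_k=\{\xi\in\mathbb R:\ 1/k\le|\xi|\le k\}.$$

**Lemma 2.1** (spectrum of a twist flow).

(a) *For $F\in L^2$, let $A(v,\xi)=\int_0^{Q(v)}F(v,s)\mathbf e(-\xi s)\,ds$. Then $\sigma_F=\|EF\|^2\Delta_0+\rho(\xi)\,d\xi$, where*
$$\rho(\xi)=\sum_{v\in J:\ \xi Q(v)\in\mathbb Z}\frac{|A(v,\xi)|^2}{|\xi Q'(v)|}.\tag{2.1}$$

(b) *If the amplitude is at least $k^2$, there are $F_1,\dots,F_k\in\ker E$ such that the matrix $(\sigma_{F_i,F_j})$ equals $\mathrm{Id}\cdot 1_{\Omega_k}\,d\xi$.*

*Proof.* Expand $F(v,s)=\sum_mc_m(v)\mathbf e(ms/Q(v))$, where $c_m(v)=A(v,m/Q(v))/Q(v)$. The flow multiplies $c_m$ by $\mathbf e(tm/Q(v))$. Hence $\sigma_F$ is the sum over $m$ of the images of $Q|c_m|^2dv$ under $v\mapsto\xi=m/Q(v)$. The term $m=0$ is the atom. For $m\ne0$ this map is a diffeomorphism onto its image, with derivative $-\xi Q'/Q$. This gives (a).

The same substitution identifies $\ker E$ with $\bigoplus_{m\ne0}L^2(m/Q(J),d\xi)$, where the flow acts as multiplication by $\mathbf e(t\xi)$. For $\xi\in\Omega_k$, the interval $\xi Q(J)$ contains at least $k$ integers, all non-zero. So $\xi$ belongs to at least $k$ of the sets $m/Q(J)$. At each such $\xi$, let $F_i$ equal $1$ in the $i$-th of these summands and $0$ in the others, and let $F_i$ vanish outside $\Omega_k$. This gives (b). ∎

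### 2.2. Stability of spectral measures

We now replace the identity in the base by a small rational rotation.

**Theorem 4** (spectral stability). *Let $W>0$, let $N_n\to\infty$ be integers, and put $\delta_n=W/N_n$. Let $\psi^n$ be the special flow over the rotation by $\delta_n$ of $\mathbb R/W\mathbb Z$ under an integrable roof $P_n$. Let $Q_n=S_{N_n}P_n$ be the period function of its closed orbits. Assume the following.*

- **(H1)** *On a neighbourhood of a proper compact arc $J$, the roofs $P_n$ converge in $C^3$ to a smooth positive function $P$, and $P'$ does not vanish on $J$.*
- **(H2)** *There are compact intervals $V_n$ with $|V_n|<\delta_n$ and $|V_n|/\delta_n\to1$, and numbers $\kappa_n$ with $|\kappa_n|\delta_n\to\infty$, such that $Q_n$ is $C^1$ on $V_n$ and $Q_n'/\kappa_n\to1$ uniformly on $V_n$.*

*Let $F$ be smooth and compactly supported in the interior of $D_J=\{(h,s):h\in J,\ 0\le s<P(h)\}$. Then*
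$$\limsup_{n\to\infty}\|\sigma^{\psi^n}_F-\sigma_F\|\le2\|EF\|^2,$$
*where $\sigma_F$ and $E$ refer to the twist flow over $J$ under $P$.*

The proof is in Section 6.

## 3. Strategy and outline

### 3.1. Coexistence of rigidity and shearing

The proof of singularity in [FKU] needs a rigid tower of almost full measure, along which the Birkhoff sums of the derivative of the roof cancel. Its key idea is that the two requirements can be prescribed independently: the size of the tower depends on the future of the renormalization, and the cancellations depend on the past. That paper also observes that running many times through a rigid tower (a *resonant* time) produces shearing.

We use both ideas, but reverse the requirement on the past. At every stage we produce a tower of almost full measure along which the cancellations *fail*. Instead of Rauzy–Veech induction we use explicit perturbations of periodic flows. The part of the past is played by a cycle of cylinders, which determines the shearing. The part of the future is played by the positions of the saddles modulo a small rotation angle, which determine the size of the tower.

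The strategy of creating asymmetry through non-minimal approximations is due to Chaika and Wright [CW]. Our source of asymmetry is the one found by Arnold [Ar]: orbits on the two sides of a saddle loop pass by the saddle a different number of times. The overall scheme of successive periodic approximations goes back to Anosov and Katok [AK].

### 3.2. The construction in genus two

Take a periodic flow with saddles $p,q$ and three cylinders of closed orbits. The orbits of one cylinder $Y$ pass twice by each saddle, and those of the other two, $Z_1$ and $Z_2$, pass once by each.

Choose a closed transversal of length $W$ through $Y$ and $Z_1$. Perturb the flow so that the return map to it becomes the rotation by $W/N$. Then $Y\cup Z_1$ is cut into two new cylinders, while $Z_2$ is untouched. The new orbits see only three of the four sectors at each saddle. As a result, the derivative of their period is asymptotic to
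$$\pm(\lambda_p^{-1}-\lambda_q^{-1})\,W^{-1}N\log N.$$
Independently of this, $N$ can be chosen so that one new cylinder fills almost all of $Y\cup Z_1$. We then repeat with $Z_2$ in place of $Z_1$, and so on.

### 3.3. From shearing to spectral measures

We do not estimate the decay of correlations. We show that each perturbation hardly changes the spectral measures of finitely many given functions, *in total variation*. Cutting the perturbed orbits open gives a spectral density close to the old one. Closing them up again replaces this density by a Riemann sum for it, with about $\log N$ sample points. The failure of cancellation is exactly what makes the number of sample points tend to infinity.

### 3.4. Organization of the rest of the paper

Section 4 gives a criterion for countable Lebesgue spectrum. In Section 5 we deduce Theorem 2 from it, assuming two propositions. Theorem 4 is proved in Section 6, and the two propositions in Sections 7 and 8. The appendices contain the local computations and the initial approximation.

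## 4. A criterion for countable Lebesgue spectrum

Passing to the limit in spectral densities is a technique used by de la Rue [dlR] and by Abdedou, Fayad and Thouvenot [AFT] for induced transformations. Detecting infinite multiplicity through almost orthogonal cyclic spaces follows [FFK]. We need the following version.

**Theorem 5** (criterion via convergence in total variation). *Let $\varphi^k$ ($k\geq1$) and $\varphi$ be flows preserving $\mu$, such that $f\circ\varphi^k_t\to f\circ\varphi_t$ in $L^2$ for all $f$ and $t$. Write $\sigma^k$ for the spectral measures of $\varphi^k$. Suppose there are finite sets $\mathcal F_k\subset L^2_0$ such that:*

- **(L1)** *$\sigma^k_f$ is absolutely continuous for all $f\in\mathcal F_k$;*
- **(L2)** *there is a map $f\mapsto f^+$ from $\mathcal F_k$ to $\mathcal F_{k+1}$ with $\|f^+-f\|\le4^{-k}$ and $\|\sigma^{k+1}_{f^+,u^+}-\sigma^k_{f,u}\|\le4^{-k}$ for all $f,u\in\mathcal F_k$;*
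- **(L3)** *$\operatorname{dist}(\phi,\mathcal F_k)\to0$ for all $\phi$ in a dense subset of $L^2_0$;*
- **(L4)** *$\mathcal F_k$ contains $f_1,\dots,f_k$ with $(\sigma^k_{f_i,f_j})=\mathrm{Id}\cdot1_{\Omega_k}\,d\xi$.*

*Then $\varphi$ has countable Lebesgue spectrum.*

*Proof.* For $f\in\mathcal F_k$, the iterated successors $f^{(l)}\in\mathcal F_l$ converge to some $\tilde f$ with $\|\tilde f-f\|\le2\cdot4^{-k}$. For $f,u\in\mathcal F_k$, the measures $\sigma^l_{f^{(l)},u^{(l)}}$ are absolutely continuous and form a Cauchy sequence in total variation. Their Fourier transforms converge to $\langle\tilde f\circ\varphi_t,\tilde u\rangle$. Hence $\sigma^\varphi_{\tilde f,\tilde u}$ is absolutely continuous, and
$$\|\sigma^\varphi_{\tilde f,\tilde u}-\sigma^k_{f,u}\|\le2\cdot4^{-k}.\tag{4.1}$$
Vectors with absolutely continuous spectral measure form a closed subspace. By (L3), this subspace is all of $L^2_0$.

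By the spectral theorem, $L^2_0=\int^\oplus K_\xi\,d\xi$, with $\varphi_t$ acting as multiplication by $\mathbf e(t\xi)$. Take $f_1,\dots,f_k$ from (L4). The densities of the measures $\sigma^\varphi_{\tilde f_i,\tilde f_j}$ form the Gram matrix $\mathsf G(\xi)$ of $k$ vectors in $K_\xi$. By (4.1),
$$\int_{\Omega_k}\sum_{i,j}|(\mathsf G(\xi)-\mathrm{Id})_{ij}|\,d\xi\le2k^24^{-k}.$$
So $\mathsf G(\xi)$ is invertible, and $\dim K_\xi\geq k$, for $\xi\in\Omega_k$ outside a set of measure at most $2k^24^{-k}$. By the Borel–Cantelli lemma, $\dim K_\xi=\infty$ almost everywhere. ∎

## 5. Lebesgue spectrum from periodic approximations

### 5.1. Periodic flows and their graphs

Call a form $\zeta$ *periodic* if every separatrix is a saddle loop and every other non-constant orbit is closed. Each saddle and its two loops form a figure eight. The complement of the figure eights is a union of *cylinders* of closed orbits. In each cylinder $\zeta=dH$, the orbits are the levels of $H$, and the *width* is the length of the range of $H$.

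Three cylinder ends are adjacent to each figure eight.

- Two of them are *legs*. The orbits in a leg follow one loop and pass once by the saddle.
- The third is the *waist*. Its orbits follow both loops and pass twice by the saddle.

The legs lie on one side of the critical level and the waist on the other. Each loop separates its own leg from the waist.

The *graph* of $\zeta$ (its Reeb graph) has the saddles as vertices and the $3g-3$ cylinders as edges, directed by increasing $H$. A vertex $p$ is a *split* if its waist is incoming and its legs are outgoing; we then set $\varepsilon_p=1$. Otherwise it is a *merge*, and $\varepsilon_p=-1$. We call $\zeta$ *admissible* if it is periodic, its graph is strongly connected, and its widths are linearly independent over $\mathbb Q$.

A *cycle* is a simple closed directed path. At each of its vertices it uses the waist and one leg. Its *imbalance* is
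$$\Lambda(\Gamma)=\sum_{p\in\Gamma}\frac{\varepsilon_p}{\lambda_p},$$
and $\Gamma$ is *unbalanced* if $\Lambda(\Gamma)\ne0$.

A *move* along $\Gamma$ replaces the edges of $\Gamma$ by those of a new cycle $\Gamma^*$ through the same vertices, in any chosen cyclic order. All other edges are kept. A move preserves the types $\varepsilon_p$. It also preserves strong connectivity, because collapsing $\Gamma$ or $\Gamma^*$ to a point gives the same graph.

A *twist annulus* is a compact annulus $B$ of closed orbits inside a cylinder, on which the derivative of the period with respect to $H$ does not vanish. The flow on $(B,\mu)$ is a twist flow. Let $\mathcal H(B)\subset L^2_0$ consist of the functions that vanish outside $B$ and have zero mean on almost every orbit. Let $\Pi_B$ be the orthogonal projection onto $\mathcal H(B)$.

### 5.2. Main steps in the proof

The first proposition realizes any move by a small perturbation. Lengths refer to a fixed Riemannian metric.

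**Proposition 5.1** (resonant perturbations). *Let $\zeta$ be admissible and let $\mathcal V$ be a full space of deformations. Let $\Gamma$ be a cycle and $U$ the union of its cylinders. Fix a move along $\Gamma$ and an edge $Y$ of $\Gamma^*$. Then there are admissible forms $\zeta_n\in\zeta+\mathcal V$ tending to $\zeta$, and diffeomorphisms $\Psi_n\to\mathrm{id}$ in $C^\infty$, such that:*

(i) *The graph of $\zeta_n$ is the result of the move. The map $\Psi_n$ sends the cylinders outside $\Gamma$, and the loops of their legs, to the corresponding cylinders and loops of $\zeta_n$. The lengths of the other loops of $\zeta_n$ tend to infinity.*

*If $\Gamma$ is unbalanced, the cylinder $Y$ of $\zeta_n$ moreover contains a twist annulus $\hat B_n$ such that:*

(ii) *The amplitude of $\hat B_n$ tends to infinity, and the cylinders of $\Gamma^*$ have total measure $\mu(\hat B_n)+o(1)$.*

(iii) *For every $f\in L^2(M)$, we have $\Pi_{\hat B_n}f\to1_U\cdot\big(f-\mu(U)^{-1}\int_Uf\,d\mu\big)$ in $L^2$.*

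(iv) *If $B\subset U$ is a twist annulus of $\zeta$ and $f,u\in\mathcal H(B)$, then $\|\sigma^{\zeta_n}_{f,u}-\sigma^\zeta_{f,u}\|\to0$.*

The second proposition tells us which moves to make.

**Proposition 5.2** (unbalanced cycles). *Consider the graph of an admissible form, with distinct exponents if $g=2$. After at most one preliminary move, one obtains a graph $G_0$ and an infinite sequence of moves $G_k\to G_{k+1}$ along cycles $\Gamma_k$ such that:*

1. *every $\Gamma_k$ is unbalanced;*
2. *$\Gamma_{k+1}$ shares an edge $Y_{k+1}$ with $\Gamma_k^*$;*
3. *every edge of every $G_k$ is replaced by some later move.*

The starting point is provided by the next lemma, proved in Appendix B.

**Lemma 5.3.** *Every $\eta\in\mathcal M$ is a limit of admissible forms in $\eta+\mathcal V$.*

### 5.3. Final arguments

*Proof of Theorem 2.* Fix a small neighbourhood of $\eta$ in $\eta+\mathcal V$. By Lemma 5.3, and Proposition 5.1(i) for the preliminary move, it contains an admissible form $\eta_0$ with graph $G_0$ as in Proposition 5.2. Choose a closed ball $\mathcal B_0$ around $\eta_0$ inside this neighbourhood.

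Say that the edges of $G_0$ are *born at time* $0$, and those of $\Gamma_k^*$ at time $k+1$. Fix a dense sequence $(\phi_i)$ in $L^2_0$, and put $\mathcal F_0=\emptyset$.

*Step 1 (The induction).* We construct admissible forms $\eta_k$ with graph $G_k$, twist annuli $B_k\subset Y_k$ for $k\geq1$, and finite sets $\mathcal F_k\subset\mathcal H(B_k)$. We write $\Pi_k=\Pi_{B_k}$ and let $U_k$ be the union of the cylinders of $\Gamma_k$. Note that $B_k\subset U_k$ by property 2. We maintain the following condition:

$(*)$ If a cylinder $Z$ of $\eta_k$ was born at time $j\geq1$, then $\mu(Z\setminus B_k)<2^{-j}$, and the loops of its legs have length greater than $j$.

Given $\eta_k$, apply Proposition 5.1 to the move along $\Gamma_k$ and the edge $Y_{k+1}$. Put $\eta_{k+1}=\zeta_n$ and $B_{k+1}=\hat B_n$, where $n$ is so large that:

- **(a)** $\eta_{k+1}$ lies in the interior of $\mathcal B_k$, and $(*)$ holds for $k+1$;
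- **(b)** the amplitude of $B_{k+1}$ is at least $(k+1)^2$;
- **(c)** (L2) holds for $f,u\in\mathcal F_k$, with $f^+=\Pi_{k+1}f$;
- **(d)** for $i\le k+1$, the function $\Pi_{k+1}\phi_i$ is within $2^{-k}$ of $1_{U_k}\cdot\big(\phi_i-\mu(U_k)^{-1}\int_{U_k}\phi_i\,d\mu\big)$.

Let us check that this is possible. The cylinders that survive the move are disjoint from $B_k$, so their strict inequalities in $(*)$ persist by (i). For the new cylinders, $(*)$ follows from (i) and (ii). Conditions (b) and (d) follow from (ii) and (iii). If $f\in\mathcal H(B_k)$, then (iii) gives $\Pi_{\hat B_n}f\to f$, so (c) follows from (iv) and (1.1).

Let $\mathcal F_{k+1}$ consist of the functions $f^+$ for $f\in\mathcal F_k$, the functions $\Pi_{k+1}\phi_i$ for $i\le k+1$, and $k+1$ functions given by (b) and Lemma 2.1(b).

Let $L_{k+1}$ be the length of the shortest loop of $\eta_{k+1}$. Compact pieces of separatrices depend continuously on the form. So we can choose a closed ball $\mathcal B_{k+1}\subset\mathcal B_k$ around $\eta_{k+1}$, of radius less than $2^{-k}$, in which no form has a saddle connection shorter than $L_{k+1}/2$.

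*Step 2 (The limit is in $\mathcal M$).* The forms $\eta_k$ converge to a form $\eta_\infty\in\bigcap_k\mathcal B_k$. Let $j(k)$ be the earliest birth time of an edge of $G_k$. By property 3, $j(k)\to\infty$. For large $k$, condition $(*)$ gives
$$L_k>j(k),\qquad\mu(M\setminus B_k)\le(3g-3)\,2^{-j(k)}.$$
The first inequality shows that $\eta_\infty$ has no saddle connections.

*Step 3 (The spectrum of the limit).* We apply Theorem 5 to the flows $\varphi^{\eta_k}$ and $\varphi^{\eta_\infty}$. For each $t$ their time-$t$ maps converge uniformly and preserve $\mu$, so they converge strongly on $L^2$. Conditions (L1) and (L4) hold by Lemma 2.1, and (L2) holds by (c). Finally, $\mu(U_k)\geq\mu(B_k)\to1$. Hence (d) gives $\Pi_k\phi_i\to\phi_i$, which proves (L3). ∎

## 6. Stability of spectral measures

*Proof of Theorem 4.* We take $n$ large and drop the index $n$ from $\delta$, $N$, $V$, $Q$ and $\kappa$. Constants $K$ may depend on $F$, $P$ and $J$, but not on $n$.

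Lift $J$ to an interval $[h_-,h_+]\subset\mathbb R$ and extend $F$ by zero to $\mathbb R^2$. Since $Q$ is $\delta$-periodic, we may translate $V$ by a multiple of $\delta$ so that
$$V\subset I:=[v_0,v_0+\delta),\qquad h_--2\delta\le v_0\le h_--\delta.$$
Almost every orbit of $\psi^n$ meets $I\times\{0\}$ exactly once per period, and then crosses $J$ once. The values of $F$ along one period of the orbit of $(v,0)$ are therefore
$$F_v(s)=\sum_{j\geq0}F\big(v+j\delta,\ s-S_jP_n(v)\big).$$
The non-zero terms have $v+j\delta\in J$, hence $j<N$, and they have disjoint supports in $s$.

Put $\hat F(h,\xi)=\int F(h,s)\mathbf e(-\xi s)\,ds$, and define
$$A(v,\xi)=\int F_v(s)\mathbf e(-\xi s)\,ds=\sum_{j\geq0}\hat F(v+j\delta,\xi)\,\mathbf e(-\xi S_jP_n(v)),\qquad R=|A|^2.$$
Let $\rho$ be the density (2.1) of $\sigma_F$. We compare it with the two densities
$$\rho_n^{\rm op}(\xi)=\int_IR(v,\xi)\,dv,\qquad\rho_n^{\rm cl}(\xi)=\sum_{v\in V:\ \xi Q(v)\in\mathbb Z}\frac{R(v,\xi)}{|\xi Q'(v)|}.$$
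The first corresponds to cutting the orbits open. The second comes from the closed orbits through $V$. These form an invariant set on which $\psi^n$ is a twist flow, so Lemma 2.1 gives
$$\sigma^{\psi^n}_F\geq\rho^{\rm cl}_n\,d\xi.\tag{6.1}$$

*Step 1 (Open orbits).* Fix $\xi\neq0$. Expanding the square and substituting $h=v+j\delta$ gives
$$\rho_n^{\rm op}(\xi)=\sum_{m\in\mathbb Z}\int\hat F(h+m\delta,\xi)\,\overline{\hat F(h,\xi)}\;\mathbf e(-\xi S_mP_n(h))\,dh.$$
On the support of the $m$-th integrand, both $h$ and $h+m\delta$ lie in $J$, and so do all the points between them. By (H1), on this support
$$|S_mP_n'|\geq|m|/K,\qquad|S_mP_n''|+|S_mP_n'''|\le K|m|.$$
Two integrations by parts bound the $m$-th term by $O(m^{-2})$, uniformly in $n$. We can thus pass to the limit term by term:
$$\rho_n^{\rm op}(\xi)\to\sum_{m\in\mathbb Z}\int_J|\hat F(h,\xi)|^2\,\mathbf e(-m\xi P(h))\,dh=\rho(\xi).$$
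The last equality is the Poisson summation formula in the variable $y=\xi P(h)$. Since $0\le(\rho-\rho_n^{\rm op})_+\le\rho$, dominated convergence gives
$$\int(\rho-\rho_n^{\rm op})_+\,d\xi\to0.\tag{6.2}$$

*Step 2 (Dependence on the orbit).* Plancherel's theorem gives $\int_I\int R\,d\xi\,dv=\|F\|^2$. It also gives $\int R(v,\xi)\,d\xi\le K/\delta$ for each $v$, so by (H2)
$$\int_{I\setminus V}\int R\,d\xi\,dv\to0.\tag{6.3}$$
Next,
$$\partial_vF_v(s)=\sum_{j\geq0}\big(\partial_hF-S_jP_n'(v)\,\partial_sF\big)\big(v+j\delta,\ s-S_jP_n(v)\big).$$
The terms again have disjoint supports, and $|S_jP_n'(v)|\le K/\delta$ in each non-zero term. Hence $\int_I\int|\partial_vA|^2\,d\xi\,dv\le K/\delta^2$. By the Cauchy–Schwarz inequality,
$$\int_I\int|\partial_vR|\,d\xi\,dv\le K/\delta.\tag{6.4}$$

*Step 3 (Closing the orbits).* Fix $\xi\ne0$. The function $y(v)=\xi Q(v)$ is strictly monotone on $V$. Integrating $R$ by parts against the fractional part of $y$ gives
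$$\Big|\sum_{v\in V:\ y(v)\in\mathbb Z}R-\int_VR\,|y'|\,dv\Big|\le2\sup_VR+\int_V|\partial_vR|\,dv\le\mathcal E(\xi),$$
where
$$\mathcal E(\xi)=\frac2{|V|}\int_VR\,dv+3\int_V|\partial_vR|\,dv.$$
By Step 2, $\int\mathcal E\,d\xi\le K/\delta$. By (H2), $|y'|=(1+o(1))|\xi\kappa|$ uniformly in $v$ and $\xi$. Dividing by $|\xi\kappa|$, we obtain
$$\Big|\rho_n^{\rm cl}(\xi)-\int_VR\,dv\Big|\le o(1)\int_VR\,dv+\frac{2\,\mathcal E(\xi)}{|\xi\kappa|}.$$
Together with (6.3), this shows that for every $c>0$
$$\int_{|\xi|\geq c}|\rho_n^{\rm cl}-\rho_n^{\rm op}|\,d\xi\le o(1)+\frac{K}{c\,|\kappa|\delta}\to0.\tag{6.5}$$

*Step 4 (Conclusion).* The positive measures $\sigma_F$ and $\sigma_F^{\psi^n}$ have the same mass $\|F\|^2$. Their distance is therefore twice the mass of the positive part of their difference. By (6.1),
$$\tfrac12\|\sigma_F-\sigma^{\psi^n}_F\|\le\|EF\|^2+\int(\rho-\rho_n^{\rm cl})_+\,d\xi.$$
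By (6.2) and (6.5), the upper limit of the last integral is at most $\int_{|\xi|<c}\rho\,d\xi$. Letting $c\to0$ completes the proof. ∎

## 7. Resonant perturbations of periodic flows

*Proof of Proposition 5.1.*

*Step 1 (A closed transversal).* At each vertex $p$ of $\Gamma$, take the loop of the leg that belongs to $\Gamma$, and cross it by a short transversal away from $p$. Join these pieces by transversals across the cylinders of $\Gamma$. We obtain a simple closed transversal $\ell$ that meets each closed orbit in $U$ exactly once.

Parametrize $\ell$ by $h\in\mathbb R/W\mathbb Z$ so that $\zeta=dh$ on $\ell$. Here $W$ is the sum of the widths along $\Gamma$. Let $h_p$ be the point where $\ell$ crosses the loop of $p$; we call these points *marked*. For unmarked $h$, let $P(h)$ be the period of $\ell(h)$. The map $\Phi(h,s)=\varphi^\zeta_s(\ell(h))$ identifies the flow on $U$ with the special flow over the identity under $P$.

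*Step 2 (A model perturbation).* For small $r_0>0$, the points $\varphi^\zeta_r(\ell(h))$ with $-r_0\le r\le0$ form an embedded collar. In it, $\zeta=dh$ and $\omega=dr\wedge dh$. Take a smooth function $\chi$ with compact support in $(-r_0,0)$ and integral one. Let $\theta=-\chi(r)\,dr$ on the collar, and $\theta=0$ elsewhere.

The vector field of $\zeta+\delta\theta$ equals $\partial_r+\delta\chi(r)\partial_h$ in the collar and is unchanged outside it. Its return map to $\ell$ is therefore $h\mapsto h+\delta$ at unmarked points. The orbit of $\ell(h_p)$ still converges to $p$. The outgoing separatrix of the same loop now first meets $\ell$ at $h_p+\delta$.

*Step 3 (Choice of the rotation).* Put one marked point at $0$. The numbers $h_p/W$ for the other marked points are, together with $1$, rationally independent, because the widths are. By Kronecker's theorem, for each $n\geq4$ there is an integer $N_n$ with $\log N_n\geq n^2$ such that, for $\delta_n=W/N_n$:

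- the marked points are distinct in $\mathbb R/\delta_n\mathbb Z$, and lie there in the cyclic order of $\Gamma^*$;
- the gap between them that corresponds to $Y$ is longer than $(1-1/n)\delta_n$.

For $\zeta+\delta_n\theta$, the outgoing separatrix considered in Step 2 meets $\ell$ at $h_p+\delta_n,\dots,h_p+N_n\delta_n=h_p$ and then converges to $p$. So it is a loop, and it crosses the collar $N_n$ times. All other orbits that meet $\ell$ are closed, and they fill one cylinder for each gap. The cylinders outside $\Gamma$ and the loops of their legs are untouched. In particular, the type of each vertex is unchanged.

Thus $\zeta+\delta_n\theta$ is periodic, and its graph is the result of the move. The new widths are the lengths of the gaps. They span over $\mathbb Q$ the same space as $W$ and the $h_p$, that is, as the old widths along $\Gamma$. Hence $\zeta+\delta_n\theta$ is admissible.

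*Step 4 (Returning to the family).* Choose $\theta'\in\mathcal V$ with the same periods as $\theta$, and set $\zeta_n=\zeta+\delta_n\theta'$. Lemma B.1 gives diffeomorphisms $\Psi_n\to\mathrm{id}$, fixing $\Sigma$ and tangent to the identity there, with $\Psi_n^*\zeta_n=\zeta+\delta_n\theta$. This proves (i).

The map $\Psi_n$ conjugates the flow of $\zeta+\delta_n\theta$ with respect to the area form $\omega_n=\Psi_n^*\omega$ to $\varphi^{\zeta_n}$. Consequently
$$\Phi_n(h,s)=\varphi^{\zeta_n}_s(\Psi_n\ell(h))$$
is a measure-preserving isomorphism from a special flow over the rotation by $\delta_n$, with some roof $P_n$, to the flow $\varphi^{\zeta_n}$ on $\Psi_n(U)$. Away from the marked points, $P_n\to P$ locally in $C^\infty$. Also $\Phi_n\to\Phi$ uniformly for bounded $s$.

The forms $\omega_n$ converge to $\omega$ in $C^\infty$ and equal $\omega$ on $\Sigma$. So Lemma A.1 gives, uniformly in $n$ and for small $\pm(h-h_p)>0$,
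$$P_n'(h)=-\frac{m_p^\pm}{\lambda_p(h-h_p)}+O(|h-h_p|^{-1/2}).\tag{7.1}$$
Here $m_p^\pm$ is the number of passages by $p$ before the orbit returns to $\ell$. It is $2$ on the side of the waist and $1$ on the side of the leg, so $m_p^--m_p^+=\varepsilon_p$. The rest of the trip stays away from $\Sigma$ and contributes $O(1)$ to (7.1).

*Step 5 (Shearing along the large tower).* From now on assume $\Lambda(\Gamma)\neq0$. Let $V_n$ be the gap corresponding to $Y$, shortened by $\delta_n/n$ at each end. Let $\hat B_n$ be the union of the closed orbits through $\Psi_n\ell(V_n)$. Their periods are $Q_n=S_{N_n}P_n$.

Let $v\in V_n$. On either side of $h_p$, the distances from $h_p$ to the points $v+j\delta_n$ form a progression $d,d+\delta_n,\dots$ with $\delta_n/n\le d\le\delta_n$. Within a fixed small neighbourhood of $h_p$, their reciprocals sum to $\delta_n^{-1}(\log N_n+O(n))$, and their inverse square roots sum to $O(n/\delta_n)$. The points outside these neighbourhoods contribute $O(1/\delta_n)$ to $Q_n'$. By (7.1),
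$$Q_n'(v)=\frac{\Lambda(\Gamma)\log N_n+O(n)}{\delta_n}\qquad(v\in V_n).\tag{7.2}$$
Since $\log N_n\geq n^2$, condition (H2) holds with $\kappa_n=\Lambda(\Gamma)\delta_n^{-1}\log N_n$. In particular, for large $n$ the set $\hat B_n$ is a twist annulus, with amplitude asymptotic to $|\Lambda(\Gamma)|\log N_n$.

By (7.1), the roofs $P_n$ are dominated by a single integrable function. The set $\Psi_n(U)\setminus\hat B_n$ lies over a subset of the circle of length at most $3W/n$, so its measure tends to zero. This proves (ii), and shows that $1_{\hat B_n}\to1_U$ in measure.

By (7.2), the oscillation of $\delta_nQ_n$ on $V_n$ tends to zero. Moreover, $\int_{V_n}Q_n=\mu(\hat B_n)\to\mu(U)$. Therefore
$$\delta_nQ_n\to\mu(U)\quad\text{uniformly on }V_n.\tag{7.3}$$

*Step 6 (Proof of (iii)).* Let $F$ be smooth, with compact support in $\{h\text{ unmarked},\ 0<s<P(h)\}$. Define $F^\circ=F\circ\Phi^{-1}$ and, for large $n$, $F_n=F\circ\Phi_n^{-1}$, both extended by zero to $M$. These functions have equal norms. Testing against continuous functions shows that $F_n\to F^\circ$ weakly, and hence
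$$\|F_n-F^\circ\|\to0.\tag{7.4}$$

Put $\bar F(h)=\int F(h,s)\,ds$. The mean of $F_n$ on the orbit corresponding to $v\in V_n$ is
$$\frac{\delta_n\sum_{j=0}^{N_n-1}\bar F(v+j\delta_n)}{\delta_nQ_n(v)}.$$
The numerator is a Riemann sum of a continuous function. By (7.3), the quotient tends uniformly to $\mu(U)^{-1}\int_UF^\circ\,d\mu$. With (7.4), this proves (iii) for $f=F^\circ$.

If $f$ vanishes on $U$, then $\|\Pi_{\hat B_n}f\|\le\|1_{\hat B_n}f\|\to0$. These two kinds of functions span a dense subspace, and projections are contractions. So (iii) holds for all $f$.

*Step 7 (Proof of (iv)).* We have $B=\Phi(D_J)$ for a compact arc $J$ without marked points, and (H1) holds on $J$. Let $f\in\mathcal H(B)$ and $\epsilon>0$. Choose a smooth $F$, compactly supported in the interior of $D_J$, with $\|F^\circ-f\|<\epsilon$. Then $\|EF\|<\epsilon$.

The measure $\sigma^{\zeta_n}_{F_n}$ is the spectral measure of $F$ for the special flow under $P_n$. Theorem 4, (7.4) and (1.1) therefore give
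$$\limsup_{n\to\infty}\|\sigma_f^{\zeta_n}-\sigma^\zeta_f\|\le2\epsilon^2+2\epsilon(2\|f\|+\epsilon).$$
As $\epsilon$ is arbitrary, (iv) holds for $u=f$. The general case follows by polarization. ∎

## 8. Producing unbalanced cycles

*Proof of Proposition 5.2.* Call a cycle *good* if it is unbalanced and either has at least three vertices or contains all the vertices.

*Step 1 (Ears).* Say that an edge *leaves* a cycle $\Gamma$ if it starts on $\Gamma$ but is not an edge of $\Gamma$. By strong connectivity such edges exist. Each of them can be continued by a shortest path back to $\Gamma$, which is trivial if the edge already ends on $\Gamma$. We call the resulting path an *ear*. It starts at a split $p\in\Gamma$, ends at a merge $q\in\Gamma$, and has its interior vertices outside $\Gamma$. If $\Gamma$ misses a vertex, then some ear has an interior vertex.

Let $\mathcal A$ be any set of vertices of $\Gamma$ other than $p$ and $q$. Make a move along $\Gamma$ that puts first $q$, then $\mathcal A$, then $p$, and then the remaining vertices. The ear and the arc of $\Gamma^*$ from $q$ to $p$ form a cycle $\Gamma_{\mathcal A}$. Its vertices are those of the ear together with $\mathcal A$, and it shares an edge with $\Gamma^*$. Adding one vertex to $\mathcal A$ changes $\Lambda(\Gamma_{\mathcal A})$ by a non-zero amount. We deduce:

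$(**)$ If $\Gamma$ has at least three vertices and the ear has an interior vertex, then $\Gamma_{\mathcal A}$ is good for some $\mathcal A$.

Indeed, take $\mathcal A$ either empty or a single vertex.

*Step 2 (A first good cycle).* If $g=2$, every cycle consists of the split and the merge. It is good because the exponents differ.

Let $g\geq3$, so that there are at least four vertices. A cycle with two vertices has an ear with an interior vertex, so there is a cycle $\Gamma$ with at least three vertices. If $\Gamma$ misses a vertex, apply $(**)$. Otherwise take any ear, and let $\mathcal A$ contain either all the other vertices or all but one of them. Both cycles $\Gamma_{\mathcal A}$ have at least three vertices, and at least one of them is unbalanced.

*Step 3 (Passing to a neighbouring good cycle).* Let $\Gamma$ be good, and let $Z$ be an edge leaving it. We claim that, after a suitable move along $\Gamma$, some good cycle contains $Z$ and shares an edge with $\Gamma^*$.

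Extend $Z$ to an ear. If the ear is a single edge, let $\mathcal A$ contain all the other vertices of $\Gamma$. Then $\Gamma_{\mathcal A}$ has the same vertices as $\Gamma$, so it is good. If the ear has an interior vertex, then $\Gamma$ misses a vertex. Being good, $\Gamma$ has at least three vertices, and $(**)$ applies.

*Step 4 (Reaching every edge).* Let $\Gamma$ be good and let $Z$ be any edge outside it. Take a shortest directed path that starts on $\Gamma$ and ends with $Z$. It uses no edge of $\Gamma$, so it survives any move along $\Gamma$. Apply Step 3 to its first edge. The new good cycle either contains $Z$ or is joined to $Z$ by a shorter path. After finitely many repetitions, $Z$ lies on the current cycle, and the next move replaces it.

Start from the cycle of Step 2 and repeat this procedure forever, each time choosing for $Z$ an oldest edge outside the current cycle. Then every edge is eventually replaced, and properties 1–3 hold. ∎

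## Appendix A. Passage times near a saddle

Let $p$ be a saddle. By the Morse lemma there are coordinates on a square $[-a,a]^2$ around $p$ in which the local Hamiltonian is $xy$. Write the area form as $\pm\varrho\,dx\wedge dy$ with $\varrho>0$. The vector field is $\pm\varrho^{-1}(x\partial_x-y\partial_y)$, so $\lambda_p=1/\varrho(0)$.

**Lemma A.1.** *The time $\tau(h)$ needed to cross a quadrant of the square along $\{xy=h\}$ satisfies*
$$\tau'(h)=-\frac1{\lambda_ph}+O(|h|^{-1/2}),$$
*with a constant depending only on $a$ and the $C^1$ norm of $\varrho$.*

*Proof.* By symmetry, consider the positive quadrant. The part of the orbit where $x\geq\sqrt h$ takes time $\int_{\sqrt h}^a\varrho(x,h/x)\,dx/x$. The derivative of this integral is
$$-\frac{\varrho(\sqrt h,\sqrt h)}{2h}+\int_{\sqrt h}^a\partial_y\varrho(x,h/x)\,\frac{dx}{x^2}=-\frac{\varrho(0)}{2h}+O(h^{-1/2}).$$
The part where $y\geq\sqrt h$ is treated in the same way. ∎

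## Appendix B. Deformations of closed forms

The first lemma is an instance of Moser's method [Mo].

**Lemma B.1.** *Let $\zeta$ have only simple saddles. Let $\theta,\theta'$ be closed forms with the same periods, whose 1-jets vanish on $\Sigma$. For small $\delta$ there are diffeomorphisms $\Psi_\delta$, fixing $\Sigma$ and tangent to the identity there, such that*
$$\Psi_\delta^*(\zeta+\delta\theta')=\zeta+\delta\theta,$$
*and $\Psi_\delta\to\mathrm{id}$ in $C^\infty$ as $\delta\to0$.*

*Proof.* Write $\theta'-\theta=db$ with $b=0$ on $\Sigma$. The 2-jet of $b$ then vanishes on $\Sigma$. Put $\alpha_s=\zeta+\delta\theta+s\delta\,db$ for $s\in[0,1]$. We look for vector fields $X_s$, depending smoothly on $(s,\delta)$, with $\alpha_s(X_s)=-b$.

Away from $\Sigma$ such fields exist because $\alpha_s\ne0$. Near a saddle, write $\alpha_s=a_1dx+a_2dy$. The pair $(a_1,a_2)$ is a coordinate system centred at the saddle. Taylor's formula gives $b=a_1b_1+a_2b_2$, where the 1-jets of $b_1,b_2$ vanish at the saddle. There we take $X_s=-b_1\partial_x-b_2\partial_y$. We patch the local solutions by a partition of unity.

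Along the isotopy generated by $\delta X_s$, the pull-back of $\alpha_s$ is constant, since $d(\delta\,\alpha_s(X_s))+\delta\,db=0$. Its time-one map is $\Psi_\delta$. ∎

*Proof of Lemma 5.3.* Closing up a recurrent orbit segment gives a closed transversal $\ell_0$ for $\eta$. By minimality, every outgoing separatrix crosses $\ell_0$. Both properties persist for nearby forms in $\eta+\mathcal V$.

Since $\mathcal V$ is full, we can choose such a form $\zeta$ with rational integrals over closed curves and irrational integrals along paths between distinct saddles. Then $\zeta$ is the differential of a circle-valued Morse function with distinct critical values, so it is periodic. The curve $\ell_0$ crosses every loop. It therefore traces a closed directed walk through all the vertices, and the graph is strongly connected.

It remains to adjust the widths $w_Z$ of the cylinders $Z$. Choose rationally independent numbers $c_Z$. Let $\theta$ equal $c_Z\chi_Z(H)\,dH$ in $Z$, where $\chi_Z$ is a bump function of integral one supported in the interior of the range of $H$. For small $\delta$, the form $\zeta+\delta\theta$ has the same orbits as $\zeta$, and its widths are $w_Z+\delta c_Z$. These are rationally independent for all but countably many $\delta$. By Lemma B.1, the form $\zeta+\delta\theta'$ is then admissible, where $\theta'\in\mathcal V$ has the same periods as $\theta$. ∎

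*Proof of Corollary 3.* Take a Riemann surface of genus $g$ and a holomorphic 1-form $\alpha$ with simple zeros. For all but countably many $\vartheta$, the form $\eta=\operatorname{Re}(e^{i\vartheta}\alpha)$ has no saddle connections.

A compact real-analytic surface embeds analytically in Euclidean space, so analytic functions can have arbitrary 2-jets on the finite set $\Sigma$. In particular, there is an analytic area form of area one for which the exponents are distinct.

Harmonic forms are analytic and represent all of $H^1(M;\mathbb R)$. Subtract differentials of analytic functions from a basis of them, so as to kill their 1-jets on $\Sigma$. Add the differentials of analytic functions that equal $1$ at one saddle and $0$ at the others, with vanishing first and second derivatives on $\Sigma$. Together these forms span a full space of analytic deformations, to which Theorem 2 applies. ∎
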